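# Ground States of Kitaev's Quantum Double Models and of Their Perturbations

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine all infinite volume ground states of Kitaev's quantum double model on $\mathbb Z^2$, for every finite group $G$ and in the presence of any sufficiently small, exponentially decaying perturbation. Cha, Naaijkens and Nachtergaele solved this problem for abelian $G$ and no perturbation.

Sections 2 and 3 fix the setting. In Section 4 we show that the pure ground states of the unperturbed model fall into one sector for each irreducible representation of the quantum double $\mathcal D(G)$, and we describe them explicitly. In Section 5 we show that a small perturbation creates no new sectors: the ground states are exactly the mixtures of lowest energy vectors of the dressed anyon sectors. In Section 6 we show that for a generic translation invariant perturbation no charged sector has such a vector, so that the ground state is unique.

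## 1. Introduction

A state of an infinite quantum spin system is a ground state if no local operation lowers its energy. In a topologically ordered system this does not single out the vacuum. An anyon cannot be removed locally, so a state containing one may be a ground state as well. The full set of ground states therefore carries information about the anyons, but it is known for few models.

The standard examples are the quantum double models of Kitaev [20], one for each finite group $G$. Their ground states were classified for abelian $G$ in Cha's dissertation [10, Chapter 4] and in his paper with Naaijkens and Nachtergaele [11]. There are $|G|^2$ sectors, and each pure ground state is equivalent to a state with a single anyon. The proof uses that $G$ is abelian and that the terms of the Hamiltonian commute. We remove both restrictions.

### 1.1. Summary of main results

**1.1.1. Ground states for arbitrary finite groups.** An extension to non-abelian groups was anticipated in [10]. Since then Hamdan [17] has studied a family of charged ground states of the non-abelian models. Bols and Vadnerkar [5] have classified the representations satisfying the cone superselection criterion, and their braided category was computed in [4]. Cheng, Higson, Polo Ojito and Prodan [13] have extended the ground state classification to a large class of stabilizer models, again built from abelian groups. To our knowledge, the complete set of ground states has not been found for any non-abelian $G$.

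Theorem 4.4 gives this set. For each irreducible representation $a$ of $\mathcal D(G)$ there is an irreducible representation $\pi_a$ of the observables, in which at least $n_a\in\{0,1,2\}$ terms of the Hamiltonian are violated. The ground states are the mixtures of vectors with exactly $n_a$ violations.

**1.1.2. Stability of the classification.** The gap above the vacuum survives small perturbations [8, 9, 23], and so does the category of anyon sectors [4, 10, 12]. These results start from the vacuum and do not control the other solutions of the ground state inequality. Yarotsky [24] proved uniqueness of the ground state for perturbations of non-interacting systems. Bachmann, De Roeck, Donvil and Fraas [1] controlled arbitrary boundary conditions for invertible frustration-free states, and observed that anyons obstruct their conclusion.

Theorem 5.4 treats any small perturbation $V$, with no symmetry assumed. It gives a quasi-local automorphism $\alpha$ and a Hamiltonian in each representation $\pi_a\circ\alpha$. The ground states are exactly the mixtures of eigenvectors at the bottom of the spectra of these Hamiltonians. The main step, Proposition 5.3, shows that every ground state contains at most three dressed excitations on average in the whole plane. All sectors occur on a nonempty open set of perturbations (Proposition 5.5).

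**1.1.3. Generic uniqueness.** A translation invariant perturbation is expected to make the anyons mobile, as it does in the models of [3, 21], and a mobile particle should have no state of lowest energy. Theorem 6.2 confirms this for every $G$: for a dense $G_\delta$ set of small translation invariant perturbations, the ground state is unique among all states. The theorem does not decide uniqueness for a prescribed perturbation, such as a given uniform field.

# Part I. Preliminaries

## 2. Infinite quantum spin systems

Each edge of $\mathbb Z^2$ carries the Hilbert space $\mathbb C[G]$. We write $\mathcal A_\Lambda$, $\mathcal A_{loc}$ and $\mathcal A$ for the observables on a set of edges $\Lambda$, the local algebra and the quasi-local algebra. Translations are denoted $T_x$, and $|\cdot|$ is the maximum norm on $\mathbb R^2$. Let $\Lambda_L$ be the set of edges in $[-L,L]^2$.

### 2.1. Dynamics

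Let $\Pi_{x,n}$ be the tracial conditional expectation onto $\mathcal A_{\Lambda_n+x}$, and put
$$\|A\|_{x,k}=\|A\|+\sup_{n\ge1}n^k\|A-\Pi_{x,n}A\|.$$
The observables for which all these norms are finite form a $*$-algebra $\mathcal A_\infty$. For $A\in\mathcal A_\infty$ we have $\Pi_{0,n}A\to A$ in each norm. Approximation by observables with disjoint supports gives
$$\|[A,B]\|\le C_k\|A\|_{x,k}\|B\|_{z,k}(1+|x-z|)^{-k}.\tag{2.1}$$

We use the following standard consequences of Lieb–Robinson bounds; see [22, Sections 3–5] and [18].

**Proposition 2.1.** *Let $d_x(s)$, for $x\in\mathbb Z^2$ and $s\in[0,1]$, be self-adjoint and piecewise norm continuous in $s$, with a common finite set of jumps. Suppose $\|d_x(s)\|_{x,k}\le c_k$ for all $k$. This family generates strongly continuous automorphisms $\alpha_s$ with $\alpha_0=\mathrm{id}$ and*
$$\tfrac{d}{ds}\alpha_s(A)=i\,\alpha_s\Big(\sum_x[d_x(s),A]\Big),\qquad A\in\mathcal A_\infty .$$

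1. *For each $k$ there are $k'$ and $C$, depending only on $k$ and $(c_j)$, such that $\|\alpha_s^{\pm1}(A)\|_{x,k}\le C\|A\|_{x,k'}$.*
2. *If $d^{(m)}_x(s)\to d_x(s)$ in norm for all $x,s$, with common bounds $c_k$, then $\alpha^{(m)}_s(A)\to\alpha_s(A)$ for all $A\in\mathcal A$.*
3. *Suppose that $d_x$ is independent of $s$, $\|d_x\|\le c$ and $\|d_x-\Pi_{x,n}d_x\|\le ce^{-\mu n}$. Then the resulting group $\tau_t$ satisfies $\|\tau_t(A)\|_{x,k}\le C(1+|t|)^{k'}\|A\|_{x,k'}$ for all real $t$, with $k'$ and $C$ depending only on $k,c,\mu$.*

### 2.2. Ground states

In the situation of (3), write $\tau_t=e^{it\delta}$, so that $\delta(A)=\sum_x[d_x,A]$ on $\mathcal A_\infty$. The algebra $\mathcal A_\infty$ is $\tau$-invariant and hence a core for $\delta$. By (2.1), so is $\mathcal A_{loc}$. A state $\omega$ is a *ground state* if
$$\omega(A^*\delta(A))\ge0$$
for all $A\in\mathcal A_{loc}$, or equivalently for all $A\in\mathcal A_\infty$. Ground states are $\tau$-invariant and form a weak\* compact face of the state space [7, Proposition 5.3.19 and Theorem 5.3.37].

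### 2.3. The spectral flow

Fix an even real Schwartz function $w$ with $\int w=1$ whose Fourier transform is supported in $[-\frac12,\frac12]$. For a dynamics $\tau$ define
$$\mathcal F(A)=\int w(t)\,\tau_t(A)\,dt,\qquad \mathcal I(A)=\int w(t)\int_0^t\tau_u(A)\,du\,dt.$$
Since $\delta$ is closed, $\mathcal I(A)$ lies in its domain and
$$i\delta(\mathcal I(A))=\mathcal F(A)-A.\tag{2.2}$$

**Proposition 2.2** ([2, Proposition 2.4], after [16]). *Let $H(s)$ be the sum of a fixed self-adjoint operator and a bounded, self-adjoint, piecewise $C^1$ function of $s$. Suppose that for $s\in[0,s_*]$ the bottom of its spectrum is a simple eigenvalue, at distance at least $\frac12$ from the rest. Let $\mathcal I_s$ refer to the dynamics of $H(s)$. Then the solution of*
$$U'(s)=i\,\mathcal I_s(H'(s))\,U(s),\qquad U(0)=I,$$
*maps the ground state space of $H(0)$ onto that of $H(s)$ for $s\le s_*$.*

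Under the same gap condition, the spectral theorem gives $\mathcal F_s(A)\psi=\langle\psi,A\psi\rangle\psi$ for a unit ground vector $\psi$ of $H(s)$.

## 3. Kitaev's quantum double models

### 3.1. The model

Orient the edges upwards and to the right. Basis vectors $|c\rangle$ are labelled by *connections*, that is, maps $c$ from edges to $G$. The *holonomy* of a path is the ordered product of the values of $c$, inverted on edges traversed backwards. A $G$-valued function $\gamma$ on the vertices acts by the gauge transformation $c(uv)\mapsto\gamma(u)c(uv)\gamma(v)^{-1}$.

Let $A_v^g$ be the gauge transformation equal to $g$ at $v$ and to the identity $e$ elsewhere, and let $A_v=|G|^{-1}\sum_gA^g_v$. Let $B_f$ project onto the connections with trivial holonomy around the face $f$.

A *cell* $y$ is a vertex or a face, and we identify a face with its centre. The operators $h_v=I-A_v$ and $h_f=I-B_f$ are commuting projections. The local Hamiltonians are
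$$H_L=\sum_{|y|<L}h_y,\qquad \|H_L\|\le8L^2 .$$

Fix $\mu>0$. A *perturbation* $V$ is a family of self-adjoint $v_{x,n}\in\mathcal A_{\Lambda_n+x}$, for $x\in\mathbb Z^2$ and $n\ge1$, with
$$\|V\|=\sup_x\sum_ne^{\mu n}\|v_{x,n}\|<\infty .$$
Put $v_x=\sum_nv_{x,n}$. We denote by $K(V)$ the set of ground states of
$$\delta_V(A)=\sum_y[h_y,A]+\sum_x[v_x,A].$$
From now on, constants $C$ depend only on $G$ and $\mu$, and constants $C_k$ also on $k$.

### 3.2. Charges

A $\mathcal D(G)$-module is a graded Hilbert space $M=\bigoplus_{k\in G}M_k$ with a unitary action of $G$ such that $gM_k=M_{gkg^{-1}}$. In a tensor product, degrees multiply and $G$ acts diagonally.

An irreducible module $a$ is supported on a conjugacy class $\mathcal C$. For $k\in\mathcal C$, its part of degree $k$ is an irreducible representation $\sigma_k$ of the centralizer $Z_k$. The multiplicity of $a$ in $M$ is that of $\sigma_k$ in $M_k$. The isotypic projection acts on $M_k$ as $\sum_{g\in Z_k}\chi_a(k,g)\,g$, where
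$$\chi_a(k,g)=\frac{\dim\sigma_k}{|Z_k|}\,\overline{\operatorname{Tr}\sigma_k(g)}\quad\text{for }k\in\mathcal C,$$
and $\chi_a(k,g)=0$ otherwise. This function is invariant under simultaneous conjugation of $k$ and $g$.

We write $0$ for the trivial module and set $n_0=0$. We set $n_a=2$ if $\mathcal C\ne\{e\}$ and $\sigma_k$ is nontrivial, and $n_a=1$ in the remaining cases.

# Part II. Results

## 4. The complete set of ground states for arbitrary finite groups

We first find the operations in a box that the rest of the Hamiltonian cannot detect. They preserve the total charge and can change everything else. The $\mathcal D(G)$ symmetry and the charge projectors come from [6, 20], and similar algebras appear in [15]. Proposition 4.3 is close to results of [5] for the triangular lattice; we prove the form that we need.

### 4.1. Global charge projectors

A *box* $\Lambda$ is a translate of some $\Lambda_L$ with $L\ge1$. Let $\partial\Lambda$ be its boundary loop. A cell is *inside* $\Lambda$ if it lies in the open square.

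Let $\mathcal O_\Lambda\subset\mathcal A_\Lambda$ be generated by the functions of $c|_{\partial\Lambda}$ and by the gauge transformations at the vertices of $\partial\Lambda$, restricted to the edges of $\Lambda$. Let $\mathcal J_\Lambda$ be its commutant in $\mathcal A_\Lambda$.

By construction, $\mathcal J_\Lambda$ contains $h_y$ for every cell inside $\Lambda$ and commutes with every other $h_y$. It also contains the observables on the edges of $\Lambda$ that do not touch $\partial\Lambda$. Abbreviating the subscript $\Lambda_L$ to $L$, we have $\mathcal A_{L-1}\subset\mathcal J_L\subset\mathcal A_L$.

Attach a module $\mathbb C[G]$ to each cell.

- For a vertex $v$, the module has degree $e$ and $G$ acts by left translation. Let $X_v$ be the orthogonal complement of the constant vector.
- For a face $f$, the vector $|k\rangle$ has degree $k$ and $G$ acts by conjugation. Let $X_f$ be the orthogonal complement of $|e\rangle$.

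In both cases $X_y^\perp$ is the trivial module. Let $M_\Lambda$ be the tensor product over the cells inside $\Lambda$, and put $M^a_\Lambda=\operatorname{Hom}_{\mathcal D(G)}(a,M_\Lambda)$.

**Lemma 4.1.** *There is an isomorphism*
$$\mathcal J_\Lambda\cong\operatorname{End}_{\mathcal D(G)}(M_\Lambda)=\bigoplus_a\mathcal B(M_\Lambda^a)$$
*under which $h_y$ is the projection onto $X_y$ in the factor $y$. Every $M^a_\Lambda$ is nonzero, and the lowest eigenvalue of $H_L$ on $M_L^a$ is $n_a$.*

*Proof.* Choose a vertex $r\in\partial\Lambda$ and a spanning tree of $\Lambda$ that contains all but one edge of $\partial\Lambda$. Let $t_v$ be the holonomy along the tree from $r$ to $v\neq r$.

The fundamental group of the graph $\Lambda$ is that of the square with the face centres removed. It has a free basis of loops at $r$, one conjugate to the boundary of each face, whose ordered product is $\partial\Lambda$. Let $\phi_f$ be their holonomies. The variables $(t_v,\phi_f)$ parametrize the connections bijectively, and the holonomy of $\partial\Lambda$ is $k=\prod_f\phi_f$.

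A gauge transformation at $v\ne r$ multiplies $t_v$ on the right and changes no other variable. One at $r$ sends every $t_v$ to $gt_v$ and every $\phi_f$ to $g\phi_fg^{-1}$. The projection $B_f$ imposes $\phi_f=e$. The Hilbert space of $\Lambda$ is therefore $\mathcal K\otimes M_\Lambda$, where $\mathcal K$ carries the $t_v$ with $v\in\partial\Lambda\setminus\{r\}$, and the $h_y$ act as stated.

The functions of $c|_{\partial\Lambda}$ are the functions of these boundary variables and of $k$. Together with right translations of the boundary variables, they generate $\mathcal B(\mathcal K)$ and the grading of $M_\Lambda$. The gauge transformations at $r$ add the action of $G$ on $M_\Lambda$. Taking the commutant gives the isomorphism.

Zero energy corresponds to the trivial module. The module $X_v$ contains exactly the nontrivial $a$ with $\mathcal C=\{e\}$. The module $X_f$ contains exactly the $a$ with $\mathcal C\ne\{e\}$ and $\sigma_k$ trivial. For $k\ne e$, the part of degree $k$ of $X_v\otimes X_f$ is the restriction of $X_v$ to $Z_k$, which contains every nontrivial irreducible representation of $Z_k$. This proves the remaining claims. ∎

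Let $D^a_\Lambda$ be the central projection of $\mathcal J_\Lambda$ onto the summand $a$. Call a gauge transformation *parallel* on a subgraph if it fixes the restriction of $c$ to that subgraph.

The parallel transformations on $\partial\Lambda$ are given by $\gamma(r)=g\in Z_k$ and $\gamma(v)=t_v^{-1}gt_v$. They fix the boundary variables and act as $g$ on $M_\Lambda$. Hence
$$D_\Lambda^a|c\rangle=\sum_{\gamma\text{ parallel on }\partial\Lambda}\chi_a(k,\gamma(r))\,|\gamma^\Lambda c\rangle,\tag{4.1}$$
where $\gamma^\Lambda$ is $\gamma$, extended by $e$ inside $\Lambda$ and applied only to the edges of $\Lambda$.

**Lemma 4.2.** *Let $\Lambda$ lie in the open square of a box $\Lambda'$. Let $Q$ be the product of $I-h_y$ over the cells inside $\Lambda'$ but not inside $\Lambda$. Then $QD^a_\Lambda=QD^a_{\Lambda'}$, and $A\mapsto QA$ is an isomorphism of $\mathcal J_\Lambda$ onto $Q\mathcal J_{\Lambda'}Q$.*

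*Proof.* Both charge projectors commute with $Q$. It therefore suffices to compare the two sides on connections that are flat on the annulus between $\partial\Lambda$ and $\partial\Lambda'$.

For such a connection, restriction gives bijections from the parallel transformations on the closed annulus to those on either boundary loop. The pairs $(k,\gamma(r))$ belonging to the two loops are simultaneously conjugate. So the coefficients in the two sums (4.1) agree.

Extend a parallel $\gamma$ on the annulus by $e$ inside $\Lambda$, and apply it to all edges of $\Lambda'$. It fixes the edges of the annulus, so the result is $\gamma^\Lambda c$. The same transformation is the product of $(\gamma|_{\partial\Lambda'})^{\Lambda'}$ and the operators $A_v^{\gamma(v)}$ for $v$ inside $\Lambda'$ but not inside $\Lambda$. These satisfy $QA_v^g=Q$, which proves the first claim.

Consequently $A\mapsto QA$ is a unital homomorphism from $\mathcal B(M_\Lambda^a)$ to $\mathcal B(QM^a_{\Lambda'})$ for each $a$. The projection $Q$ replaces each additional factor of $M_{\Lambda'}$ by the trivial module, so $QM_{\Lambda'}\cong M_\Lambda$. The two matrix algebras have the same size, and the homomorphism is an isomorphism. ∎

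### 4.2. Superselection sectors

Write $Q_{L,L'}$ for the projection of Lemma 4.2 when the boxes are $\Lambda_L$ and $\Lambda_{L'}$. For $A\in\mathcal J_{L'}$ define $\mathbb E_L(A)\in\mathcal J_L$ by
$$Q_{L,L'}AQ_{L,L'}=Q_{L,L'}\mathbb E_L(A).$$
This does not depend on $L'$. The map $\mathbb E_L$ is positive and unital, so it extends to $\mathcal A$.

In any representation, let $Q_L$ be the strong limit of $Q_{L,L'}$ as $L'\to\infty$. We omit the symbol of the representation when it is clear. The projection $Q_L$ commutes with $\mathcal J_L$, and
$$Q_LAQ_L=Q_L\mathbb E_L(A),\qquad Q_LD^a_{L'}=Q_LD_L^a\quad(L'\ge L).\tag{4.2}$$

Choose a pure state $\varphi_a$ of $\mathcal J_1$ in the summand $a$, with $\varphi_0(H_1)=0$. Put $\omega_a=\varphi_a\circ\mathbb E_1$, and let $(\pi_a,\mathcal H_a,\Omega_a)$ be its GNS triple.

Let $P_L$ be the projection onto $\ker H_L$. It is minimal in $\mathcal J_L$ by Lemma 4.1, and $\omega_0(P_L)=1$. Thus
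$$P_LAP_L=\omega_0(A)P_L,\qquad A\in\mathcal A_{L-1}.\tag{4.3}$$
In particular, $\omega_0$ is the unique frustration-free state, and it is translation invariant.

**Proposition 4.3.**

1. *The representation $\pi_a$ is irreducible. In it $Q_L\uparrow I$, and $Q_L\mathcal H_a\cong M_L^a$ as a $\mathcal J_L$-module.*
2. *We have $\pi_a(D_L^b)\to\delta_{a,b}I$ strongly. Hence the $\pi_a$ are mutually inequivalent.*
3. *A state $\omega$ with $\sum_y\omega(h_y)<\infty$ has the form $\sum_a\operatorname{Tr}(\rho_a\pi_a(\cdot))$, with unique positive trace class operators $\rho_a$.*
4. *For every $x$, $\pi_a\circ T_x\cong\pi_a$.*

*Proof.* Let $p$ be the support projection of $\varphi_a$. By Lemma 4.2, $pQ_{1,L}$ is a minimal projection in the summand $a$ of $\mathcal J_L$, and it has expectation one in $\omega_a$. So $\omega_a$ is pure on every $\mathcal J_L$, and hence on $\mathcal A$. Since $Q_L\Omega_a=\Omega_a$, (4.2) gives $Q_L\mathcal H_a=\mathcal J_L\Omega_a\cong M_L^a$. These spaces have dense union, which proves (1). The second identity in (4.2) then gives (2).

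For (3), let $\Omega$ be the GNS vector of $\omega$. Then
$$\|(I-Q_L)\Omega\|^2\le\sum_{|y|\ge L}\omega(h_y)\to0.$$
By (4.2), the functional given by $Q_L\Omega$ is the composition of a positive functional on $\mathcal J_L$ with $\mathbb E_L$. By (1) and (4.2), it is a finite sum of functionals given by vectors in the spaces $Q_L\mathcal H_a$. Thus $\omega$ is a norm limit of normal functionals of $\bigoplus_a\pi_a$, and is itself normal. The stated form and its uniqueness follow from (1) and (2).

By (3), the pure state $\omega_a\circ T_x$ is a vector state of some $\pi_b$. Lemma 4.2 gives $\omega_a(D^a_{\Lambda_L+x})=1$ for large $L$, so $b=a$. ∎

It follows that $\mathcal H_a$ is the orthogonal sum, over finite sets of cells $Y$, of the spaces
$$\mathcal H_a(Y)\cong\operatorname{Hom}_{\mathcal D(G)}\Big(a,\bigotimes_{y\in Y}X_y\Big)$$
on which $h_y=1$ exactly for $y\in Y$. The operator $N=\sum_yh_y$ is self-adjoint on $\mathcal H_a$, has lowest eigenvalue $n_a$, and implements the unperturbed dynamics. Local observables preserve its form domain $\mathcal Q_a$, and $\bigcup_LQ_L\mathcal H_a$ is a form core.

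### 4.3. The complete set of ground states

For each $a$, choose a unit vector $\xi_a\in M^a_L$ with $H_L\xi_a=n_a\xi_a$ and an orthonormal basis $(\eta_{a,j})_j$ of $M_L^a$. Define
$$R_{a,j}=|\xi_a\rangle\langle\eta_{a,j}|\in\mathcal J_L,\qquad\mathcal R_L(B)=\sum_{a,j}R_{a,j}^*BR_{a,j}.$$
This map resets the box to a state of least energy with the same total charge. It is unital and completely positive, and it fixes every observable that commutes with $\mathcal J_L$. Moreover,
$$\mathcal R_L(H_L)=\sum_an_aD^a_L\le H_L,\qquad\sum_{a,j}R^*_{a,j}[B,R_{a,j}]=\mathcal R_L(B)-B.\tag{4.4}$$

**Theorem 4.4.** *Let $G$ be a finite group and $\omega$ a state. The following are equivalent.*

1. *$\omega\in K(0)$.*
2. *$\omega\big(H_L-\sum_an_aD_L^a\big)=0$ for all $L\ge1$.*
3. *$\omega=\sum_a\operatorname{Tr}(\rho_a\pi_a(\cdot))$, where each $\rho_a\ge0$ is supported on the nonzero space $\bigoplus_{|Y|=n_a}\mathcal H_a(Y)$.*

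*In particular, the equivalence classes of pure ground states correspond bijectively to the irreducible representations of $\mathcal D(G)$.*

*Proof.* Assume (1) and sum the ground state inequality over the $R_{a,j}$. By (4.4) this gives $\omega(\mathcal R_L(H_L)-H_L)\ge0$. The operator in brackets is nonpositive, so (2) holds.

Assume (2). Then $\sum_y\omega(h_y)\le2$, so Proposition 4.3(3) applies. Letting $L\to\infty$ in (2) gives $\sum_a\operatorname{Tr}\rho_a(N-n_a)=0$, which is (3).

Finally, if $\psi\in\mathcal H_a$ satisfies $N\psi=n_a\psi$ and $A$ is local, then $\langle\psi,A^*\delta_0(A)\psi\rangle=\langle A\psi,(N-n_a)A\psi\rangle\ge0$. So (3) implies (1). ∎

For abelian $G$, condition (2) is the boundary condition found in [10, 11]. Non-abelian groups allow ground states of a new kind. In $G=S_3$, a fixed 3-cycle $k$ is a product of two transpositions in three ways, and $Z_k$ permutes these cyclically. Hence, for either nontrivial character of $Z_k$, the corresponding sector has ground states that violate two arbitrarily distant plaquettes and no star.

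## 5. Stability of the classification

After a perturbation, resetting a box also changes the energy along its boundary. A norm estimate of this cost grows with $L$, while the gain may be of order one. We therefore bound the cost by the number of excitations that are present, and compare boxes of different sizes.

### 5.1. Relative bounds

This subsection adapts the method of Bravyi, Hastings and Michalakis [8, 9]; see also [23]. We need it in a form that applies to all states, and not only to the vacuum representation.

**Lemma 5.1.** *Let $A\in\mathcal A_\infty$ be self-adjoint with $\pi_0(A)\Omega_0=0$. For every state $\varphi$ and every $x\in\mathbb Z^2$,*
$$|\varphi(A)|\le C\|A\|_{x,6}\sum_y(1+|x-y|)^{-4}\varphi(h_y).$$

*Proof.* By translation and scaling, assume $x=0$ and $\|A\|_{0,6}=1$. For $n\ge2$ let $A'=\Pi_{0,n-1}A$. By (4.3),
$$\|A'P_n\|=\|A'\Omega_0\|\le\|A-A'\|.$$
With $P_0=I$, it follows that $\|AP_n\|\le C(1+n)^{-6}$ for all $n\ge0$.

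Put $p_n=P_n-P_{n+1}$. Then $A=\sum_{m,n}p_mAp_n$ in norm, and $\|p_mAp_n\|\le C(1+m)^{-3}(1+n)^{-3}$. Two applications of the Cauchy–Schwarz inequality give
$$|\varphi(A)|\le C\Big(\sum_n(1+n)^{-3}\varphi(p_n)^{1/2}\Big)^2\le C\sum_n(1+n)^{-4}\varphi(p_n).$$
Finally, $p_n\le\sum_{n\le|y|<n+1}h_y$. ∎

A *path of speed $\epsilon\le1$* is a continuous, piecewise affine family of perturbations $V(s)$, $s\in[0,1]$, with $V(0)=0$ and $\|V'(s)\|\le\epsilon$. Let $\delta_s$, $\mathcal F_s$ and $\mathcal I_s$ refer to $V(s)$. Let $\alpha_s$ be generated by $d_x(s)=-\mathcal I_s(v_x'(s))$, and define
$$\mathcal Z_s(A)=\alpha_s(\mathcal F_s(A))-\omega_0\big(\alpha_s(\mathcal F_s(A))\big)I,\qquad W_x(s)=\int_0^s\mathcal Z_r(v_x'(r))\,dr.$$
By Proposition 2.1 and the decay of $w$, these objects are well defined and $\mathcal Z_s(A)$ is norm continuous in $s$. Uniformly over all such paths,
$$\|\mathcal Z_s(A)\|_{x,k}\le C_k\|A\|_{x,k'},\qquad\|W_x(s)\|_{x,k}\le C_k\epsilon.\tag{5.1}$$

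**Proposition 5.2.** *There is $\epsilon_1>0$ such that the following hold for every path of speed $\epsilon\le\epsilon_1$, every $s$ and every $A\in\mathcal A_\infty$.*

1. *$\alpha_s\circ\delta_s\circ\alpha_s^{-1}(A)=\sum_y[h_y,A]+\sum_x[W_x(s),A]$.*
2. *$\pi_0(\mathcal Z_s(A))\Omega_0=0$.*
3. *For every state $\varphi$, $\sum_x|\varphi(W_x(s))|\le\kappa\sum_y\varphi(h_y)$, where $\kappa=C\epsilon\le\frac14$.*

*Proof.* If (2) holds on $[0,s]$, then (3) holds at $s$ for small $\epsilon_1$, by Lemma 5.1 and (5.1). It remains to prove (1) and (2).

Suppose first that only finitely many $v_x$ are nonzero along the path, and let $v(s)\in\mathcal A$ be their sum. Then $\alpha_s(A)=U^*AU$, where $U'=iDU$, $U(0)=I$ and $D=\mathcal I_s(v')$.

The derivations $\delta_s=\delta_0+[v(s),\cdot\,]$ have a common domain, which is a Banach algebra in the graph norm of $\delta_0$. By (2.2), $D$ is piecewise continuous in that norm. So $U$ lies in the domain and is piecewise $C^1$ there. The Leibniz rule gives
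$$\alpha_s\circ\delta_s\circ\alpha_s^{-1}=\delta_0+[B(s),\cdot\,],\qquad B=U^*\delta_0(U)+U^*vU .$$
Using (2.2) again,
$$B'=U^*\big(i\delta_s(D)+v'\big)U=\alpha_s(\mathcal F_s(v')).$$
Thus $B(s)$ differs from $\sum_xW_x(s)$ by a scalar, which proves (1).

On $\mathcal H_0$, the operator $N+v(s)$ implements the perturbed dynamics, and $U^*(N+v)U=N+B$. Let $g(s)$ be the difference between its two lowest min-max values. This function is continuous, and $g(0)\ge1$.

Suppose $g\ge\frac12$ on $[0,s]$. By Proposition 2.2, $U(r)\Omega_0$ is the ground vector for $r\le s$. It is then an eigenvector of $\mathcal F_r(A)$, so (2) holds on $[0,s]$. The operator $N+\sum_xW_x(s)$ therefore annihilates $\Omega_0$ and, by (3), is at least $\frac34N$. Hence $g(s)\ge\frac34$. By continuity $g$ never reaches $\frac12$, and (2) holds on $[0,1]$.

For a general path, discard the $v_x$ with $|x|>m$ and let $m\to\infty$. By Proposition 2.1(2) the dynamics converge pointwise in norm. Dominated convergence gives the same for $\mathcal F_s$ and $\mathcal I_s$. A second use of Proposition 2.1(2) gives convergence of $\alpha_s$, and then of $\mathcal Z_s$ and $W_x(s)$. So (2) passes to the limit. For (1), take the limit in
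$$\alpha_s^{(m)}\big(\delta_s^{(m)}(A)\big)=\sum_y[h_y,\alpha_s^{(m)}(A)]+\sum_x[W^{(m)}_x(s),\alpha_s^{(m)}(A)].$$
The sums are dominated uniformly in $m$, by (2.1), (5.1) and Proposition 2.1(1). ∎

### 5.2. A bound on the number of excitations

Fix a path of speed $\epsilon\le\epsilon_1$ and a point $V=V(s)$ on it, and drop $s$ from the notation. Let $\tilde\delta$ be the derivation in Proposition 5.2(1). Since $\alpha$ maps $\mathcal A_\infty$ onto itself, $\omega\in K(V)$ if and only if $\varphi=\omega\circ\alpha^{-1}$ satisfies
$$\varphi(A^*\tilde\delta(A))\ge0,\qquad A\in\mathcal A_{loc}.\tag{5.2}$$

**Proposition 5.3.** *If $\epsilon_1$ is small enough, every state $\varphi$ satisfying (5.2) has $\sum_y\varphi(h_y)\le3$.*

*Proof.* Put $m(L)=\varphi(H_L)$ and $\varphi'=\varphi\circ\mathcal R_L$. Summing (5.2) over the $R_{a,j}$ and using (4.4) gives
$$m(L)\le2+\sum_x|\varphi'(W_x)-\varphi(W_x)|.$$

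For $|x|>2L$, let $n=|x|-L-1\ge(|x|-1)/2$. The observable $\Pi_{x,n}W_x$ is supported outside $\Lambda_L$, so $\mathcal R_L$ fixes it. By (5.1), the term $x$ is at most $C\epsilon|x|^{-6}$. These terms sum to at most $C\epsilon$.

For $|x|\le2L$, apply Lemma 5.1 to $\varphi$ and $\varphi'$ separately. The cells with $|y|\ge3L$ contribute at most $C\epsilon$, because
$$\sum_{|x|\le2L}\ \sum_{|y|\ge3L}(1+|x-y|)^{-4}\le C.$$
The other cells contribute at most $C\epsilon\,(\varphi(H_{3L})+\varphi'(H_{3L}))$. Since $\mathcal R_L$ fixes $h_y$ for $|y|\ge L$, (4.4) gives $\varphi'(H_{3L})\le m(3L)$.

Altogether $m(L)\le2+C\epsilon(1+m(3L))$, with $C$ independent of $L$. Choose $\epsilon_1$ so that $C\epsilon_1\le\frac1{10}$. Iterating $j$ times,
$$m(L)\le\tfrac73+10^{-j}m(3^jL)\le\tfrac73+8L^2\big(\tfrac9{10}\big)^j.$$
Let $j\to\infty$ and then $L\to\infty$. ∎

### 5.3. The complete set of perturbed ground states

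For $\psi,\psi'\in\mathcal Q_a$ define
$$q(\psi,\psi')=\sum_y\langle\psi,h_y\psi'\rangle+\sum_x\langle\psi,W_x\psi'\rangle.$$
By Proposition 5.2(3) and polarization, the sums converge absolutely, and
$$(1-\kappa)N\le q\le(1+\kappa)N.\tag{5.3}$$
So $q$ is closed and defines a self-adjoint operator $H^a$ on $\mathcal H_a$. Put
$$E_a=\inf\operatorname{spec}H^a,\qquad\mathcal G_a=\ker(H^a-E_a).$$
The space $\mathcal G_a$ may be zero.

**Theorem 5.4.** *Let $G$ be a finite group and $\mu>0$. There is $\epsilon_1>0$ with the following property. Let $\|V\|\le\epsilon_1$, and construct $\alpha$ and $H^a$ from any path of speed $\epsilon\le\epsilon_1$ through $V$, for example $s\mapsto sV$.*

1. *$K(V)$ consists exactly of the states*
$$\omega=\sum_a\operatorname{Tr}\big(\rho_a\,\pi_a(\alpha(\cdot))\big),$$
*where $\rho_a\ge0$ is supported on $\mathcal G_a$ and $\sum_a\operatorname{Tr}\rho_a=1$. The $\rho_a$ are unique, and $\operatorname{Tr}\rho_a=\lim_L\omega(\alpha^{-1}(D_L^a))$.*
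2. *$|E_a-n_a|\le\kappa n_a$. The sector $0$ contains exactly one ground state, $\omega_V=\omega_0\circ\alpha$, and its gap is at least $1-\kappa$.*
3. *There is $k$ such that for all $\omega\in K(V)$ and $A\in\mathcal A_\infty$,*
$$\sum_{x\in\mathbb Z^2}|\omega(T_xA)-\omega_V(T_xA)|\le C\|A\|_{0,k}.$$
4. *If the path is translation invariant, so is $\omega_V$, and no other ground state is invariant under a nonzero translation.*

*Proof.* For $\psi\in\mathcal Q_a$ and local $A$,
$$\langle\psi,A^*\tilde\delta(A)\psi\rangle=q(A\psi,A\psi)-q(A^*A\psi,\psi).\tag{5.4}$$
If $\psi\in\mathcal G_a$, the last term equals $E_a\|A\psi\|^2$, so the right side is nonnegative. Hence every state listed in (1) is a ground state.

Conversely, let $\omega\in K(V)$. By Propositions 5.3 and 4.3, it has the stated form with unique $\rho_a\ge0$, whose traces are given by the stated limit. It remains to locate their supports.

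Let $\psi$ be a unit eigenvector of $\rho_a$ with nonzero eigenvalue. Its vector state is dominated by a multiple of $\omega\circ\alpha^{-1}$. So $\psi\in\mathcal Q_a$, and this state satisfies (5.2) because $K(V)$ is a face.

Write $\|\eta\|_+=\|(I+N)^{1/2}\eta\|$ and $r_L=(I-Q_L)\psi$, so that $\|r_L\|_+\to0$. For $\eta\in Q_L\mathcal H_a\cong M_L^a$, let $A_L(\eta)\in\mathcal J_L$ equal $|\eta\rangle\langle Q_L\psi|$ in the summand $a$ and zero in the others. This operator has norm at most $\|\eta\|$ and commutes with $h_y$ for $|y|\ge L$. It also satisfies $A_L(\eta)^*H_LA_L(\eta)\le\langle\eta,N\eta\rangle I$. Therefore
$$A_L(\eta)\psi=\|Q_L\psi\|^2\eta+A_L(\eta)r_L,\qquad\|A_L(\eta)r_L\|_+\le\|\eta\|_+\|r_L\|_+ .$$

Fix a unit vector $\xi\in\bigcup_LQ_L\mathcal H_a$, and take $A=A_L(\xi)$ with $L$ large. Then $A^*A=A_L(Q_L\psi)$. The last estimate shows that $A\psi\to\xi$ and $A^*A\psi\to\psi$ in the norm $\|\cdot\|_+$. Now (5.2)–(5.4) give $q(\xi,\xi)\ge q(\psi,\psi)$. Since $\xi$ ranges over the unit vectors of a form core, $\psi$ minimizes $q$ and lies in $\mathcal G_a$. This proves (1).

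Statement (2) follows from (5.3), because the kernel of $N$ in $\mathcal H_0$ is $\mathbb C\Omega_0$.

For (3), we may take $A$ self-adjoint. Ground states are invariant under the dynamics and hence under $\mathcal F$. With $\varphi=\omega\circ\alpha^{-1}$, this gives
$$\omega(T_xA)-\omega_V(T_xA)=\varphi(\mathcal Z(T_xA)).\tag{5.5}$$
Apply Lemma 5.1 and (5.1) to the right side, sum over $x$, and use Proposition 5.3.

For a translation invariant path, $\alpha$ commutes with translations, so $\omega_V$ is invariant. If $\omega\circ T_z=\omega$ with $z\ne0$, the sum in (3) contains $|\omega(A)-\omega_V(A)|$ infinitely many times. Hence $\omega=\omega_V$. ∎

No sector can be omitted from the theorem.

**Proposition 5.5.** *Every neighbourhood of $0$ contains a nonempty open set of perturbations for which all $\mathcal G_a$ are nonzero.*

*Proof.* Let $v=0$ and $f=(\frac12,\frac12)$. For small $\lambda\in(0,\frac12)$, let $V_*$ have the single term $v_{0,1}=-\lambda(h_v+h_f)$. Use the path that goes linearly to $V_*$ on $[0,\frac12]$ and then to $V_*+V$.

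On the first segment the dynamics fixes $v_{0,1}$. Since $w$ is even, $\alpha_{1/2}=\mathrm{id}$, and $q$ at $s=\frac12$ is the form of $N_*=N-\lambda(h_v+h_f)$. By (5.1) and Lemma 5.1, the second segment changes $q$ by at most $C\|V\|N\le2C\|V\|N_*$.

By the proof of Lemma 4.1, $\mathcal H_a(Y)\ne0$ for some $Y\subset\{v,f\}$ with $|Y|=n_a$. So $N_*$ has the eigenvalue $(1-\lambda)n_a$. On the orthogonal complement of the finite-dimensional space $\bigoplus_{Y\subset\{v,f\}}\mathcal H_a(Y)$, it is at least $(1-\lambda)n_a+\lambda$. For small $\|V\|$, the min-max principle places $E_a$ strictly below the essential spectrum of $H^a$. ∎

## 6. Generic uniqueness of the ground state

Let $\mathcal X$ be the separable Banach space of translation invariant perturbations, those with $v_{x,n}=T_x(v_{0,n})$. Let $\mathcal U\subset\mathcal X$ be the open ball of radius $\epsilon_1/3$ about $0$. All paths in this section lie in $\mathcal X$.

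Choose a real basis of the self-adjoint part of each $\mathcal A_{\Lambda_n}$, and list all these basis elements as $A_1,A_2,\dots$. Let $\mathbf A_j\in\mathcal X$ be the perturbation formed by the translates of $A_j$.

We show that a charged ground state forces $E_a$ to have a corner in one of the directions $\mathbf A_j$, and that corners are rare. The second step is modelled on the classical argument for generic uniqueness of translation invariant equilibrium states [14].

### 6.1. Distinguishing charged ground states

For a unit vector $\psi\in\mathcal G_a$, let $\omega_\psi$ be the corresponding ground state, and put
$$\ell_\psi(A)=\sum_x\big(\omega_\psi(T_xA)-\omega_V(T_xA)\big).$$
By Theorem 5.4(3), this is a continuous functional on $\mathcal A_\infty$.

**Lemma 6.1.** *Let $V\in\mathcal U$, $a\ne0$ and $\mathcal G_a\ne0$. Then for some $j$, $\ell_\psi(A_j)$ is not constant on the unit sphere of $\mathcal G_a$.*

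*Proof.* Suppose otherwise. By linearity and continuity, $\ell_\psi$ is independent of $\psi$ on all of $\mathcal A_\infty$. Evaluating it on $\alpha^{-1}(B)$ shows that
$$\sum_x\langle\psi,T_x(B)\psi\rangle\ \text{ is independent of }\psi\tag{6.1}$$
for every local $B$ with $\omega_0(B)=0$.

By Proposition 4.3(4), translations are implemented on $\mathcal H_a$ by unitaries $S_x$, with $S_0=I$. By irreducibility they form a projective representation of $\mathbb Z^2$. They preserve $q$, and hence $\mathcal G_a$.

Let $b_x=I-(I-h_x)(I-h_{x+(1/2,1/2)})$. Using the lexicographic order, define on $\mathcal H_a$
$$F_x=b_x\prod_{z<x}(I-b_z).$$
This projection locates the first excitation. Since $a\neq0$, every $Y$ with $\mathcal H_a(Y)\neq0$ is finite and nonempty. So the $F_x$ are mutually orthogonal and sum to $I$. They satisfy $S_zF_xS_z^*=F_{x+z}$.

Let $O$ be a contraction on $\mathcal H_a$ that commutes with all $S_x$, and fix $z\in\mathbb Z^2$. By Kaplansky's density theorem, there is a sequence of local contractions $O_i$ converging strongly to $F_zOF_0$. Apply (6.1) to $B=b_zO_ib_0$. The term $x$ is bounded by $\|b_{x+z}\psi\|\,\|b_x\psi\|$, which is summable because $\psi\in\mathcal Q_a$. By dominated convergence,
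$$\sum_x\langle F_{x+z}\psi,OF_x\psi\rangle$$
is independent of $\psi$.

As $z$ varies, these numbers are the Fourier coefficients of the continuous function $\theta\mapsto\langle\psi_\theta,O\psi_\theta\rangle$, where $\psi_\theta=\sum_xe^{i\theta\cdot x}F_x\psi$. Setting $\theta=0$, we see that $\langle\psi,O\psi\rangle$ is constant on the unit sphere of $\mathcal G_a$. Taking for $O$ the projection onto a closed invariant subspace of $\mathcal G_a$, we conclude that the $S_x$ act irreducibly on $\mathcal G_a$.

Let $\mathcal M$ be the von Neumann algebra generated by the $S_x$. Every unit vector $\eta$ in the range of some $F_x$ satisfies $\langle\eta,S_z\eta\rangle=\delta_{z,0}$. These vectors therefore define one and the same normal tracial state on $\mathcal M$. It is faithful because they span a dense subspace. Thus $\mathcal M$ is finite.

By irreducibility, restriction to $\mathcal G_a$ is a normal homomorphism of $\mathcal M$ onto $\mathcal B(\mathcal G_a)$. So $\mathcal B(\mathcal G_a)$ is isomorphic to a direct summand of $\mathcal M$, and $\dim\mathcal G_a<\infty$.

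Let $P$ project onto $\mathcal G_a$. The numbers $\operatorname{Tr}(PF_x)$ do not depend on $x$, and their sum over $\mathbb Z^2$ is $\dim\mathcal G_a$. This is impossible when $0<\dim\mathcal G_a<\infty$. ∎

### 6.2. Uniqueness

**Theorem 6.2.** *Let $G$ be a finite group.*

1. *The set of $V\in\mathcal U$ with $K(V)=\{\omega_V\}$ is a dense $G_\delta$ in $\mathcal U$.*
2. *Let $V=\sum_jt_j\mathbf A_j$, where the $t_j$ are independent random variables without atoms, $|t_j|\le r_j$, and $\sum_jr_j\|\mathbf A_j\|<\epsilon_1/3$. Then $K(V)=\{\omega_V\}$ almost surely.*

*Proof.* Consider the triples $(V,\omega,u)$ in which $V\in\mathcal U$, $u\in\mathcal A$ is unitary, and both $\omega$ and $\omega'=\omega(u^*\cdot u)$ lie in $K(V)$. They form a closed subset of a Polish space, where states carry the weak\* topology and unitaries the norm topology.

By Theorem 5.4(3), the sum $\sum_x(\omega-\omega')(T_xA_j)$ converges on this set. It is a Borel function, being a pointwise limit of continuous ones. Let $\mathcal E_j\subset\mathcal U$ be the projection of the set where it is nonzero. Then $\mathcal E_j$ is analytic, so it has the Baire property and is universally measurable [19, Theorems 21.6 and 21.10].

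If $K(V)\ne\{\omega_V\}$, then $\mathcal G_a\ne0$ for some $a\ne0$, by Theorem 5.4. By Kadison's transitivity theorem, any two vector states of $\pi_a\circ\alpha$ are related by a unitary in $\mathcal A$. Lemma 6.1 therefore gives $V\in\bigcup_j\mathcal E_j$.

We claim that $\mathcal E_j$ meets each line parallel to $\mathbf A_j$ in a countable set. Suppose that the line meets $\mathcal U$ in a chord. Go from $0$ to one end of the chord and then along it, at constant speed. This path has speed at most $\epsilon_1$, and on the chord $v_x'(s)=\beta\,T_xA_j$ with a constant $\beta\ne0$.

Write $q_s$, $E_a(s)$ and $\mathcal G_a(s)$ for the objects of Section 5 along this path. For fixed $\psi\in\mathcal Q_a$, on the chord,
$$\frac d{ds}q_s(\psi,\psi)=\beta\sum_x\langle\psi,\mathcal Z_s(T_xA_j)\psi\rangle.$$
Indeed, the terms are continuous in $s$, and Lemma 5.1 and (5.1) bound them by a summable function of $x$ that does not depend on $s$. If $\psi$ is a unit vector in $\mathcal G_a(s)$, the derivative at $s$ equals $\beta\ell_\psi(A_j)$, by (5.5).

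Suppose $V(s_0)\in\mathcal E_j$, with witnesses $\omega$ and $\omega'$. These states have the same weights $\operatorname{Tr}\rho_a$. If $\ell_\psi(A_j)$ were constant on the unit sphere of each $\mathcal G_a(s_0)$, the sum defining $\mathcal E_j$ would vanish. So some $\mathcal G_a(s_0)$ contains two unit vectors for which the derivatives above differ.

The two functions $q_s(\psi,\psi)$ lie above $E_a(s)$ and touch it at $s_0$. If $\lambda$ is a rational number strictly between their slopes, then $s_0$ is a strict local maximum of $E_a(s)-\lambda s$. A real function has only countably many strict local maxima, since each is the unique maximum on some interval with rational endpoints. There are countably many pairs $(a,\lambda)$, and the claim follows.

By the Kuratowski–Ulam theorem [19, Theorem 8.41], each $\mathcal E_j$ is meagre. So uniqueness holds on a comeagre, hence dense, subset of $\mathcal U$. The state space is compact and metrizable, and $V\mapsto K(V)$ has closed graph. Thus each set $\{V:\operatorname{diam}K(V)\ge1/n\}$ is closed, and the set of uniqueness is a $G_\delta$. This proves (1).

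For (2), condition on all $t_i$ with $i\ne j$. The claim and Fubini's theorem give $\mathbb P(V\in\mathcal E_j)=0$. Summing over $j$ completes the proof. ∎
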